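\documentclass[reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathfrak F}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Poisson Level Statistics at Every Energy\\ for Random Operators on Finite Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aizenman and Warzel showed that a random Schr\"odinger operator on a finite regular tree has asymptotically Poisson level statistics at almost every energy, provided that its finite-volume Lyapunov exponents are equicontinuous. We remove this hypothesis, the exceptional set of energies, and the regularity of the tree. For iid potentials with a bounded density and a finite moment of some positive order, the eigenvalue process on any tree with $N$ vertices and bounded degree is Poisson up to an error $N^{-\kappa}$. This holds at every energy and every strength of the disorder. We also show that the density of states is continuous, and that the spectrum is pure point on the canopy graph and on every other local limit of finite trees of bounded degree.
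\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{An overview}

Poisson statistics of energy levels is usually derived from localization, as in the work of Molchanov \cite{Mol} and Minami \cite{Min}. On the infinite regular tree, weak disorder does not localize: the spectrum has an absolutely continuous part \cite{Kle,ASW,AW13,DS}. Aizenman and Warzel \cite{AW} discovered that the levels of \emph{finite} regular trees can be Poissonian even at such energies. They explained this by showing that the relevant limit of these trees, the canopy graph, carries pure point spectrum.

Both results of \cite{AW} are conditional. Besides a mild condition {\bf A1} on the potential, they need a condition {\bf A2}: the functions
\[
E\mapsto \E\log\big|\langle\delta_0,(H_{\T_L}-E)^{-1}\delta_0\rangle\big|
\]
must be equicontinuous as the depth $L$ of the tree varies. This is checked there for the Cauchy distribution, and \cite{AK} is indicated for distributions close to it. We know of no verification for, say, the uniform distribution at weak disorder.

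The later results on level statistics that we have found require strong localization. Geisinger \cite{Gei} treats graphs of degree at most $K+1$ on which fractional moments of the Green function decay at a rate of at least $43\log K$. Narayanan \cite{Nar} treats higher-rank potentials on regular trees at large disorder.

Under {\bf A1} alone we prove the following.
\begin{enumerate}
\item The conclusion of the main theorem of \cite{AW} holds at \emph{every} energy, and its intensity is a continuous function of the energy.
\item The Poisson law holds on \emph{all} finite trees of bounded degree, with an error that is a negative power of the volume.
\item The spectrum is pure point on every local limit of such trees, including the canopy graph.
\end{enumerate}

\subsection{The random operator on a finite tree}

Fix $\Delta\ge2$ and $W_0,E_0<\infty$. An \emph{admissible tree} is a finite tree $\T$ with degrees at most $\Delta$, together with a deterministic potential $W:\T\to[-W_0,W_0]$. On $\ell^2(\T)$ let
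\begin{equation}
H_\T=A+W+V,
\end{equation}
where $A$ is the adjacency operator and $V$ is multiplication by iid random variables $(\omega_x)$. Our only hypothesis on them is the first one of \cite{AW}.

\medskip
\noindent{\bf Assumption A1:} The variables $\omega_x$ have a bounded density $\varrho$, and $\E|\omega_x|^\tau<\infty$ for some $\tau>0$.
\medskip

The model of \cite{AW} is the rooted tree $\T_L$ with branching number $K\ge2$ and depth $L$, with $W$ equal to a constant $b$ on the leaves and zero elsewhere. Throughout, $C,c,\kappa$ are positive constants that depend only on $\varrho,\Delta,W_0,E_0$. The values of $C$ and $c$ may change from line to line. We write $n_\T(I)$ for the number of eigenvalues of $H_\T$ in $I$.

\begin{theorem}[Poisson approximation]\label{thm:main}
Assume {\bf A1}. Let $\T$ be an admissible tree with $N$ vertices, and let $I_1,\dots,I_m$ be disjoint subintervals of an interval $J\subset[-E_0,E_0]$ of length $\ell/N$. If $Z_1,\dots,Z_m$ are independent Poisson variables with $\E Z_j=\E\,n_\T(I_j)$, then
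\begin{equation}
d_{\rm TV}\Big(\big(n_\T(I_j)\big)_{j\le m},\,(Z_j)_{j\le m}\Big)\le C\,(m+\ell^2)\,N^{-\kappa}.
\end{equation}
\end{theorem}

We add two comments.
\begin{enumerate}
\item One may take $\ell=N^{\kappa/4}$ and $m\approx N^{\kappa/2}$. The approximation thus covers windows much longer than $1/N$, at a resolution much finer than $1/N$.
\item For a path with $W=0$, Poisson statistics is classical, and Han \cite{Han} has recently obtained it for bounded singular potentials. The difficulty addressed here is the exponential growth of volume.
\end{enumerate}

\subsection{The canopy graph and other local limits}

Denote the eigenvalues of $H_\T$ by $E_\alpha$ and its normalized eigenfunctions by $\psi_\alpha$. The rescaled eigenvalue process at $E$ and the mean density of states measure are
\[
\mu_\T^E=\sum_\alpha\delta_{|\T|(E_\alpha-E)},\qquad \nu_\T=|\T|^{-1}\,\E\,n_\T .
\]

\begin{theorem}[Poisson statistics at every energy]\label{thm:limit}
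Assume {\bf A1}. Let $\T_n$ be admissible trees such that $|\T_n|\to\infty$ and $\nu_{\T_n}\to\nu$ weakly. Then $\nu$ has a continuous density $d$. For every $E\in\R$, the process $\mu^E_{\T_n}$ converges in distribution to the Poisson process of constant intensity $d(E)$.
\end{theorem}

For regular trees, $\nu_{\T_L}$ converges under {\bf A1} to the density of states measure of the canopy graph \cite[Thm.~1.2]{AW}. Theorem~\ref{thm:limit} therefore gives \cite[Thm.~1.1]{AW} without {\bf A2} and without exceptional energies. By continuity, the intensity is positive on a dense, relatively open subset of the support of $\nu$.

A random rooted tree $(\mathcal G,W,o)$ is a \emph{local limit} of admissible trees $\T_n$ if, for each $r$, the ball of radius $r$ around a uniformly chosen vertex of $\T_n$ converges in distribution, together with its potential $W$, to the ball around $o$. We define $H_{\mathcal G}=A+W+V$ with $V$ independent of $(\mathcal G,W,o)$. The local limit of the trees $\T_L$ is the canopy graph.

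\begin{theorem}[Localization]\label{thm:loc}
Assume {\bf A1}. For every admissible tree with $N$ vertices and every $\varepsilon\in(0,1]$,
\begin{equation}\label{eq:loc}
\E\sum_{|E_\alpha|\le E_0}\ \sum_{y\in\T}|\psi_\alpha(y)|^2\,\one\{|\psi_\alpha(y)|^2<\varepsilon\}\le CN\varepsilon^\kappa .
\end{equation}
On every local limit $\mathcal G$ of admissible trees, $H_{\mathcal G}$ almost surely has only pure point spectrum.
\end{theorem}

This removes {\bf A2} from \cite[Thm.~1.3]{AW}. For trees of polynomial growth, localization was studied by Breuer \cite{Bre}. Being a local limit cannot be replaced by having a single end, since \cite{AW} constructs single-ended trees with singular continuous spectrum.

\section{Ingredients for Poisson statistics on trees}

\subsection{Eigenvalue counts and spectral averaging}

For $F\subset\T$ let $H_F$ be the restriction of $H_\T$ to $\ell^2(F)$, and let $n_F$ count its eigenvalues. We use the following bounds \cite{Weg,Min,GV}.

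\begin{proposition}[Wegner, Minami]\label{prop:WM}
For every bounded interval $I$,
\[
\E\,n_F(I)\le\|\varrho\|_\infty|F||I|,\qquad
\E\big[n_F(I)(n_F(I)-1)\big]\le\big(\pi\|\varrho\|_\infty|F||I|\big)^2 .
\]
In particular, the spectrum of $H_F$ is almost surely simple.
\end{proposition}

All energies below are real and, unless stated otherwise, lie in $[-E_0,E_0]$. A fixed $E$ is almost surely not an eigenvalue of any $H_F$. Put $G_F(u,v)=\langle\delta_u,(H_F-E)^{-1}\delta_v\rangle$ and, for $y\in F$,
\begin{equation}
\sigma_{F,y}=E-W_y+\sum_{u\in F,\,u\sim y}G_{F\setminus y}(u,u),\qquad
\varphi_{F,y}=\delta_y-\sum_{u\in F,\,u\sim y}G_{F\setminus y}(\cdot,u).
\end{equation}
Neither depends on $\omega_y$. The function $\varphi_{F,y}$ is the unique solution of $(H_F-E)\varphi=0$ on $F\setminus y$ with $\varphi(y)=1$. We omit the index $F$ when $F=\T$.

The Schur complement formula and the resolvent identity give
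\begin{equation}\label{eq:schur}
G_F(y,y)=\frac1{\omega_y-\sigma_{F,y}},\qquad
\sigma_{F,y}(E)-\sigma_{F,y}(E')=(E-E')\,\langle\varphi_{F,y}(E),\varphi_{F,y}(E')\rangle .
\end{equation}
With $s=\min\{\tau,1/2\}$, Assumption {\bf A1} yields
\begin{equation}\label{eq:frac}
\sup_{\zeta\in\mathbb C}\E|\omega_y-\zeta|^{-s}\le C,\qquad\text{and hence}\qquad \E|G_F(y,y)|^{\pm s}\le C .
\end{equation}
Fix a Borel version of $\varrho$ with values in $[0,\|\varrho\|_\infty]$, and define the local density of states
\[
d_{F,y}(E)=\E\,\varrho(\sigma_{F,y}(E))\le\|\varrho\|_\infty .
\]
We need spectral averaging \cite{SW} in the following exact form.

\begin{lemma}\label{lem:av}
Let $f(E)\ge0$ be a measurable function of $E\in\R$ and of $(\omega_v)_{v\ne y}$. Then
\begin{equation}\label{eq:av}
\E\sum_\alpha|\psi_\alpha(y)|^2f(E_\alpha)=\int_\R\E\big[\varrho(\sigma_y(E))f(E)\big]\,dE .
\end{equation}
Almost surely, $\psi_\alpha=\psi_\alpha(y)\,\varphi_y(E_\alpha)$ whenever $\psi_\alpha(y)\ne0$.
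\end{lemma}

\begin{proof}
Fix $(\omega_v)_{v\ne y}$. By \eqref{eq:schur}, $\sigma_y'=\|\varphi_y\|^2>0$, and the spectral measure of $\delta_y$ has an atom of mass $1/\sigma_y'(E)$ at each solution of $\sigma_y(E)=\omega_y$. Substituting $\omega_y=\sigma_y(E)$ between consecutive poles of $\sigma_y$ gives \eqref{eq:av}. In particular, the eigenvalues of $H_{\T\setminus y}$ almost surely carry no mass. The last claim then follows from the uniqueness of $\varphi_y$.
\end{proof}

Thus $d_\T=|\T|^{-1}\sum_y d_y$ is a density of $\nu_\T$.

\subsection{The strategy and the key estimate}

As in \cite{AW}, we cut the tree into independent pieces by deleting a few vertices. This barely moves the levels if the eigenfunctions at those vertices are much smaller than their mean square $1/N$ suggests. The next theorem is a quantitative form of the negligibility condition of \cite{AW}, valid at every vertex of every admissible tree.

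\begin{theorem}[Small amplitudes]\label{thm:amp}
Assume {\bf A1}. If $\T$ is admissible, $|\T|\le N$, $x\in\T$, and $I\subset[-E_0,E_0]$ is an interval, then
\begin{equation}
\E\,\#\big\{\alpha:\ E_\alpha\in I,\ |\psi_\alpha(x)|^2>N^{-1-\kappa}\big\}\le CN^{1-\kappa}|I| .
\end{equation}
\end{theorem}

Multifractal amplitudes on finite regular trees have been predicted in the physics literature \cite{TM,STM}.

The proof needs the Green function to decay strictly faster than the inverse square root of the volume. For complex energies on the infinite regular tree, this follows from a strict Jensen inequality of Aizenman, Sims and Warzel \cite{ASW}. The role of {\bf A2} in \cite{AW} is to carry that bound to real energies in finite volume.

We keep the energy real. We show that wherever the density of states is not very small, the Green function of a nearby subtree has a law that dominates a multiple of the Cauchy law. Averaging over that component replaces the subtree by an absorbing boundary condition, and a Jensen argument then applies. Cauchy averaging itself goes back to Lloyd \cite{Llo}, and Drogin and Smart \cite{DS} use it to project the tree recursion onto the real line. The new point is that the recursion supplies a Cauchy component even when $\varrho$ has none.

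The vertices to be deleted are chosen as follows. Every finite tree $F$ has a \emph{centroid} $x_F$, whose deletion leaves components of size at most $|F|/2$. Given $M\ge1$, start from $\T$ and keep deleting a centroid from each component with more than $M$ vertices. Let $\F$ be the family of components that get split, and call the remaining components the \emph{final pieces}. The members of $\F$ that contain a given vertex are nested, have sizes above $M$, and at least halve at each step. Hence, for $0<\gamma\le1$,
\begin{equation}\label{eq:centroid}
\sum_{F\in\F}|F|^{1-\gamma}=\sum_{y\in\T}\ \sum_{F\in\F,\,F\ni y}|F|^{-\gamma}\le\frac{|\T|\,M^{-\gamma}}{1-2^{-\gamma}} .
\end{equation}
In particular, at most $2|\T|/M$ vertices are deleted.

\section{Decay of the Green function at real energies}

The goal of this section is the following estimate.

\begin{theorem}[Decay beyond the square root of the volume]\label{thm:decay}
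Assume {\bf A1}. If $\T$ is admissible, $|\T|\le N$, $x\in\T$ and $|E|\le E_0$, then
\begin{equation}
\sum_{y\in\T}\min\Big\{d_y(E),\ \Pb\big(\varphi_y(x)^2>N^{-1-\kappa}\big)\Big\}\le CN^{1-\kappa}.
\end{equation}
\end{theorem}

\subsection{Estimates along one path}

Let $x=x_1,\dots,x_k,x_{k+1}=y$ be a path in $\T$. Absorb the side branches into the variables
\[
U_j=\omega_{x_j}+W_{x_j}-E-\sum_{u\sim x_j,\ u\text{ off the path}}G_{\T\setminus x_j}(u,u),\qquad 1\le j\le k .
\]
They are independent, each is the sum of a variable with density $\varrho$ and an independent real variable, and $\E|U_j|^s\le C$. We call any sequence with these properties a \emph{chain}. For $z\in\R$ define
\begin{equation}
R_0(z)=z,\qquad R_j(z)=\frac1{U_j-R_{j-1}(z)},\qquad P_k(z)=\prod_{j=1}^kR_j(z).
\end{equation}
Then $1/P_k(z)$ is the determinant of the Jacobi matrix with diagonal $(U_1-z,U_2,\dots,U_k)$ and off-diagonal entries $1$. Also $\E|R_j(z)|^s\le C$ for $j\ge1$, and by induction
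\begin{equation}\label{eq:contr}
R_k(z)-R_k(z')=(z-z')P_k(z)P_k(z').
\end{equation}
For the chain of a path, $R_j(0)=G_{\T\setminus x_{j+1}}(x_j,x_j)$ and $\varphi_y(x_j)=-R_j(0)\varphi_y(x_{j+1})$. Therefore
\begin{equation}\label{eq:prod}
|\varphi_y(x)|=|P_k(0)| .
\end{equation}

\begin{lemma}\label{lem:chain}
For every chain, all $z,z'\in\R$, $k\ge1$ and $t>0$:
\begin{enumerate}
\item[(a)] $\Pb\big(\big|\log|P_k(z)|-\E\log|P_k(z)|\big|>t\big)\le2\exp(-c\min\{t,t^2/k\})$;
\item[(b)] $\E\log|P_k(z)|\le C-ck$;
\item[(c)] the laws of $R_k(z)$ and $R_k(z')$ are within $Ce^{-ck}$ in total variation.
\end{enumerate}
\end{lemma}

One-dimensional estimates of this kind are well known; see \cite{DKS,GK}. Appendix~\ref{app} proves the uniform version stated here.

\begin{lemma}\label{lem:bc}
Let $\mathcal S\subset\T$ be a subtree that is joined to $\T\setminus\mathcal S$ only at the vertex $w\in\mathcal S$, and let $y\in\mathcal S$ be at distance $r\ge1$ from $w$. Let $\sigma^z$ be the value of $\sigma_{\mathcal S,y}$ when $W_w$ is replaced by $W_w-z$. Then
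\begin{equation}\label{eq:bc}
|d_y-\E\,\varrho(\sigma^z)|\le Ce^{-cr}\qquad\text{for all }z\in\R .
\end{equation}
Consequently, for any two distinct vertices $x,y$ of $\T$,
\begin{equation}\label{eq:delete}
|d_{\T,y}-d_{\T\setminus x,y}|\le Ce^{-c\,\dist(x,y)} .
\end{equation}
\end{lemma}

\begin{proof}
Use the chain of the path from $w$ to $y$ in $\mathcal S$. Then $\sigma^z$ is $R_r(z)$ plus a term that is independent of the chain and does not involve $z$. By Lemma~\ref{lem:chain}(c), $\E\varrho(\sigma^z)$ varies by at most $Ce^{-cr}$ over $z\in\R$. Moreover $\sigma_{\T,y}=\sigma^Z$, where
\[
Z=\sum_{u\sim w,\,u\notin\mathcal S}G_{\T\setminus w}(u,u)
\]
is independent of the potential on $\mathcal S$. This proves \eqref{eq:bc}. For \eqref{eq:delete}, take $z=0$ and let $\mathcal S$ be the component of $\T\setminus x$ containing $y$. The case of adjacent $x,y$ is trivial.
\end{proof}

\subsection{A Cauchy component}

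Root $\T$ at $x$ and write $|v|=\dist(x,v)$. Let $\T_v$ consist of $v$ and its descendants, and put $\Gamma_v=G_{\T_v}(v,v)$. Then
\begin{equation}\label{eq:rec}
\Gamma_v=\Big(\omega_v+W_v-E-\sum_{u\text{ child of }v}\Gamma_u\Big)^{-1}.
\end{equation}
We say that $w$ is \emph{$p$-Cauchy} if the law of $\Gamma_w$ dominates the measure $p\,dt/(\pi(1+t^2))$.

\begin{lemma}\label{lem:cauchy}
There are constants $c_1,C_1,r_0>0$ with the following property. If $w$ has a descendant $y$ at distance $r\ge r_0$ with $d_y(E)\ge e^{-c_1r}$, then $w$ is $e^{-C_1r}$-Cauchy.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bc} with $\mathcal S=\T_w$. If $c_1$ is half the rate in \eqref{eq:bc} and $r_0$ is large, then
\begin{equation}\label{eq:allz}
\E\,\varrho(\sigma^z)\ge\tfrac12e^{-c_1r}\qquad\text{for all }z\in\R .
\end{equation}

Fix all the variables except $\omega_y$. Apart from finitely many values of $z$, each of the equations $1/\Gamma_w=z$ and $\omega_y=\sigma^z$ says that $E$ is an eigenvalue of $H_{\T_w}-z|\delta_w\rangle\langle\delta_w|$. By \eqref{eq:contr}, $z\mapsto\sigma^z$ is a M\"obius map with derivative $P_r(z)^2$. Hence $1/\Gamma_w$ has the density
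\[
z\mapsto\E\big[\varrho(\sigma^z)P_r(z)^2\big].
\]

The three-term recursion for the determinant gives
\[
|P_r(z)|^{-1}\le\max\{1,|z|\}\,\Pi,\qquad \Pi=\prod_{j\le r}(1+|U_j|),\qquad \E\,\Pi^s\le C^r .
\]
Choose $C'$ so that $\|\varrho\|_\infty\Pb(\Pi>e^{C'r})\le\frac14e^{-c_1r}$ for all $r\ge1$. By \eqref{eq:allz}, the density is then at least $\frac14e^{-(c_1+2C')r}/(1+z^2)$. The claim follows because the Cauchy law is invariant under $z\mapsto1/z$.
\end{proof}

\subsection{A lower bound on the mean decay}

\begin{proposition}\label{prop:flow}
For every $\varepsilon>0$ there are $a\in(0,1]$ and $C_\varepsilon<\infty$, depending also on $\varrho,\Delta,W_0,E_0$, such that the following holds. If $k\ge1$, $0<p\le1/2$, and $\A$ is a nonempty set of $p$-Cauchy vertices with $|w|=k$, then
\begin{equation}\label{eq:flow}
\frac1{|\A|}\sum_{w\in\A}\E\log\varphi_w(x)^{-2}\ \ge\ (1+a)\log(p|\A|)-a\varepsilon k-C_\varepsilon .
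\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: absorbing vertices.}
The variables $(\Gamma_w)_{|w|=k}$ and $(\omega_v)_{|v|<k}$ are independent, and they determine every quantity used below. For each $w\in\A$ independently, sample $\Gamma_w$ by first tossing a coin with success probability $p$. On success use the Cauchy law, and otherwise use the normalized remainder of the law of $\Gamma_w$. The remainder is at most twice the law of $\Gamma_w$.

Let $\Y\subset\A$ be the set of successes, and let $\E_\Y$ denote expectation given $\Y$. Until Step 4 we fix a nonempty $\Y$. The variables above remain independent under this conditioning.

On level $k$ put $\tilde\Gamma_w=i$ for $w\in\Y$, and $\tilde\Gamma_w=\Gamma_w$ otherwise. Define $\tilde\Gamma_v$ for $|v|<k$ by the recursion \eqref{eq:rec}. These values lie in the closed upper half-plane. As in \eqref{eq:frac},
\begin{equation}\label{eq:tmom}
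\E_\Y|\tilde\Gamma_v|^{\pm s}\le C\qquad(|v|\le k).
\end{equation}
The same bounds hold if only some of the Cauchy variables are replaced by $i$. We claim that
\begin{equation}\label{eq:harm}
\E_\Y\log|\Gamma_v|=\E_\Y\log|\tilde\Gamma_v|\qquad(|v|<k).
\end{equation}

To see this, replace the Cauchy variables one at a time. As a function of one of them, say $t$, the value at $v$ is either constant or a composition of maps $t\mapsto(\zeta-t)^{-1}$ with $\im\zeta\le0$. Such a composition is a M\"obius map with no zero or pole in the open upper half-plane. So \eqref{eq:harm} follows from
\begin{equation}\label{eq:poisson}
\int\log|t-\zeta|\,\frac{dt}{\pi(1+t^2)}=\log|i-\zeta|\qquad(\im\zeta\le0).
\end{equation}

\emph{Step 2: an identity for the imaginary parts.}
Let $\pi_v=|\Y\cap\T_v|/|\Y|$ and $Q_v=\im\tilde\Gamma_v$. Then $Q_v>0$ exactly when $\pi_v>0$, and from now on we consider only such vertices. We have
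\[
Q_w=1\quad(w\in\Y),\qquad Q_v=|\tilde\Gamma_v|^2\sum_{u\text{ child of }v}Q_u\quad(|v|<k).
\]
Thus $Q_v$ lies between $|\tilde\Gamma_v|$ and a product of factors $|\tilde\Gamma_u|^2$ along a path to $\Y$, so $\log Q_v$ is integrable. For the children $u$ of $v$ put $q_u=\pi_u/\pi_v$, and define
\[
h_v=-\sum_uq_u\log q_u,\qquad
g_v=\E_\Y\Big[\log\sum_uQ_u-\sum_uq_u\log\frac{Q_u}{q_u}\Big].
\]
The expression in brackets is nonnegative by Jensen's inequality. By \eqref{eq:harm},
\[
\E_\Y\log Q_v=\E_\Y\log\Gamma_v^2+\sum_uq_u\,\E_\Y\log Q_u+h_v+g_v .
\]
Multiply by $\pi_v$ and sum over $|v|<k$. The terms with $Q$ telescope, and $\sum_v\pi_vh_v=\log|\Y|$ by the chain rule for entropy. Therefore
\begin{equation}\label{eq:tele}
\E_\Y\log Q_x=\frac1{|\Y|}\sum_{w\in\Y}\E_\Y\log\prod_{v\in[x,w)}\Gamma_v^2+\log|\Y|+\sum_{|v|<k}\pi_vg_v ,
\end{equation}
where $[x,w)$ is the path from $x$ to $w$ without $w$. The left side is at most $C$ by \eqref{eq:tmom}.

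Take the chain of the path from $x$ to $w\in\Y$. The product $\prod_{v\in[x,w)}\Gamma_v$ is the inverse determinant of the Jacobi matrix with diagonal $(U_1,\dots,U_{k-1},U_k-\Gamma_w)$. It therefore equals $P_k(0)/(1-\Gamma_wR_k(0))$. Since $\Gamma_w$ is Cauchy and independent of the chain, \eqref{eq:poisson} gives
\[
\E_\Y\log\big(1-\Gamma_wR_k(0)\big)^2=\E_\Y\log\big(1+R_k(0)^2\big)\le C .
\]
Together with \eqref{eq:prod} and \eqref{eq:tele}, this yields
\begin{equation}\label{eq:cond}
\frac1{|\Y|}\sum_{w\in\Y}\E_\Y\log\varphi_w(x)^{-2}\ge\log|\Y|+\sum_{|v|<k}\pi_vg_v-C .
\end{equation}

\emph{Step 3: the gain from branching.}
Let $q_v^*$ be the largest of the weights $q_u$ at $v$. We show that
\begin{equation}\label{eq:gap}
g_v\ge c\,(1-q^*_v)\qquad(|v|\le k-2).
\end{equation}

For $|u|<k$ we have $Q_u=\im\zeta/|\omega_u-\zeta|^2$, where $\zeta$ is independent of $\omega_u$. By \eqref{eq:tmom} there is a constant $B$ such that $|\omega_u-\zeta|\le B$ with conditional probability at least $3/4$. On this event, confining $\log Q_u$ to an interval of length $4\theta$ confines $(\omega_u-\operatorname{Re}\zeta)^2$ to an interval of length at most $4\theta B^2$. That confines $\omega_u$ to a set of measure at most $4B\sqrt\theta$, determined by $\zeta$. So there is a constant $\theta\in(0,1)$ such that, given $\Y$, the variable $\log Q_u$ lies in any given interval of length $4\theta$ with probability at most $1/2$.

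Suppose $q_v^*<1$, and let $u_1,u_2$ be children with the two largest weights. Both weights are at least $(1-q_v^*)/\Delta$. Put
\[
t_u=\log\frac{Q_u}{q_u}-\sum_{u'}q_{u'}\log\frac{Q_{u'}}{q_{u'}} .
\]
Since $\sum_uq_ut_u=0$,
\[
g_v=\E_\Y\log\Big(1+\sum_uq_u\,(e^{t_u}-1-t_u)\Big).
\]
Given $\Y$, the variables $Q_{u_1}$ and $Q_{u_2}$ are independent. Hence $|t_{u_1}-t_{u_2}|\ge2\theta$ with probability at least $1/2$. On that event one of the two has modulus at least $\theta$, and the sum is at least $(e^{-\theta}-1+\theta)(1-q_v^*)/\Delta$. This proves \eqref{eq:gap}.

Choose $\lambda\ge1$ with $\Delta e^{-\lambda}\le\varepsilon$. Use $q\log(1/q)\le1-q$ for the largest weight and $q\log(1/q)\le\lambda q+e^{-\lambda}$ for the others. This gives
\[
h_v\le(\lambda+1)(1-q_v^*)+\varepsilon .
\]
On level $k-1$ use $h_v\le\log\Delta$ instead. The weights $\pi_v$ sum to one on each level, so \eqref{eq:gap} implies
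\[
\log|\Y|=\sum_v\pi_vh_v\le\frac{\lambda+1}{c}\sum_v\pi_vg_v+\varepsilon k+\log\Delta .
\]
With $a=\min\{1,c/(\lambda+1)\}$, the right side of \eqref{eq:cond} is therefore at least $(1+a)\log|\Y|-a\varepsilon k-C_\varepsilon$.

\emph{Step 4: averaging over $\Y$.}
Multiply the resulting inequality by $|\Y|$ and take the expectation; both sides vanish when $\Y$ is empty. The variable $\varphi_w(x)$ does not involve the subtree $\T_w$, so it is independent of the coin at $w$. The left side thus becomes $p\sum_{w\in\A}\E\log\varphi_w(x)^{-2}$. On the right, $\E|\Y|=p|\A|$, and $\E[|\Y|\log|\Y|]\ge p|\A|\log(p|\A|)$ by convexity. Division by $p|\A|$ gives \eqref{eq:flow}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:decay}}

\begin{proof}
We may assume that $N$ is large. By \eqref{eq:prod} and Lemma~\ref{lem:chain}(a),(b), there is a constant $\Lambda$ such that
\begin{equation}\label{eq:far}
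\Pb\big(\varphi_y(x)^2>N^{-2}\big)\le2N^{-c}\qquad\text{if }|y|\ge\Lambda\log N .
\end{equation}
Let $a$ be the constant of Proposition~\ref{prop:flow} for $\varepsilon=1/(4\Lambda)$. Let $C_2>0$ be an upper bound for $\E\log R_j(0)^2$ over all chains and all $j\ge1$. Choose $\eta>0$ with
\[
\eta\,(C_1+\log\Delta)\le a/32,\qquad \eta\,C_2\le a/8,
\]
and put $r=\lceil\eta\log N\rceil$ and $p=e^{-C_1r}$.

The vertices with $|y|\ge\Lambda\log N$ are covered by \eqref{eq:far}. Those with $|y|\le r$ number at most $CN^{a/32}$. Those with $d_y<e^{-c_1r}$ contribute at most $N^{1-c_1\eta}$ to the sum. For each remaining $y$, let $w$ be its ancestor at distance $r$. Then $1\le|w|<\Lambda\log N$, and $w$ is $p$-Cauchy by Lemma~\ref{lem:cauchy}.

Call a $p$-Cauchy vertex $w$ \emph{slow} if
\[
\E\log\varphi_w(x)^{-2}\le(1+a/2)\log N .
\]
Let $\A_k$ be the set of slow vertices on a level $k$ with $1\le k<\Lambda\log N$. If it is nonempty, Proposition~\ref{prop:flow} gives
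\[
(1+a)\log(p|\A_k|)\le(1+3a/4)\log N+C,\qquad\text{so}\qquad p|\A_k|\le CN^{1-a/8}.
\]
Hence the number of remaining $y$ for which $w$ is slow is at most
\[
C\,\Delta^re^{C_1r}N^{1-a/8}\log N\le CN^{1-a/16}.
\]

Finally, suppose that $w$ is not slow. The chain from $x$ to $y$ extends the chain from $x$ to $w$ by $r$ terms. So
\[
\E\log\varphi_y(x)^2\le-(1+a/2)\log N+C_2r\le-(1+a/4)\log N .
\]
Since $|y|<\Lambda\log N$, Lemma~\ref{lem:chain}(a) with $t=(a/16)\log N$ gives
\[
\Pb\big(\varphi_y(x)^2>N^{-1-a/8}\big)\le2N^{-c}.
\]
The theorem follows, with $\kappa$ the smallest of the exponents gained in these cases.
\end{proof}

\section{Proof of the Poisson law}

\subsection{Eigenfunctions at a given vertex}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Insert $1=\sum_y|\psi_\alpha(y)|^2$ into the count. By Lemma~\ref{lem:av}, $|\psi_\alpha(x)|\le|\varphi_y(x;E_\alpha)|$ whenever $\psi_\alpha(y)\ne0$. By \eqref{eq:av}, the expected count is therefore at most
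\[
\int_I\sum_y\E\big[\varrho(\sigma_y)\,\one\{\varphi_y(x)^2>N^{-1-\kappa}\}\big]\,dE .
\]
Each summand is bounded both by $d_y$ and by $\|\varrho\|_\infty\Pb(\varphi_y(x)^2>N^{-1-\kappa})$. Now apply Theorem~\ref{thm:decay}.
\end{proof}

\begin{lemma}\label{lem:norm}
There is a constant $\beta\in(0,1/2]$ such that, for admissible $\T$ with $|\T|\le N$, $x\in\T$, $|E|\le E_0$ and $t\ge0$,
\begin{equation}
\E\min\big\{1,\,t\|\varphi_x(E)\|^2\big\}\le CN^{-\beta}(1+tN).
\end{equation}
In particular, $\Pb(\|\varphi_x(E)\|^2>N)\le CN^{-\beta}$.
\end{lemma}

\begin{proof}
We have $\|\varphi_x\|^2=1+\sum_{u\sim x}S_u$ with
\[
S_u=\sum_\alpha\frac{|\psi_\alpha(u)|^2}{(E_\alpha-E)^2},
\]
where the eigenpairs are those of the component of $\T\setminus x$ containing $u$. Take $\kappa\le1$ from Theorem~\ref{thm:amp} with $E_0+1$ in place of $E_0$, and let $\beta=\kappa/2$. Let $\Omega_u$ be the event that both of the following hold:
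\begin{itemize}
\item no $E_\alpha$ lies within $N^{-1-\beta}$ of $E$;
\item $|\psi_\alpha(u)|^2\le N^{-1-\kappa}$ for every $E_\alpha$ within $N^{-1+\beta}$ of $E$.
\end{itemize}
By the Wegner bound and Theorem~\ref{thm:amp}, $\Pb(\Omega_u^c)\le CN^{-\beta}$. Use the Wegner bound for the eigenvalues within $N^{-1+\beta}$ of $E$, and \eqref{eq:av} for the others. This gives
\[
\E[S_u\one_{\Omega_u}]\le\|\varrho\|_\infty\Big(N^{-\kappa}\int_{|\xi|\ge N^{-1-\beta}}\frac{d\xi}{\xi^2}+\int_{|\xi|\ge N^{-1+\beta}}\frac{d\xi}{\xi^2}\Big)\le CN^{1-\beta}.
\]
Sum over the at most $\Delta$ neighbors $u$. The last claim is the case $t=1/N$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
Let $F\subset\T$ be a subtree and $x\in F$. Inertia is additive under Schur complements, so almost surely
\[
n_F((-\infty,E))=n_{F\setminus x}((-\infty,E))+\one\{\omega_x<\sigma_{F,x}(E)\}.
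\]
Let $I\subset J$ have endpoints $E,E'$. Then $|n_F(I)-n_{F\setminus x}(I)|$ is the indicator of the event that $\omega_x$ lies between $\sigma_{F,x}(E)$ and $\sigma_{F,x}(E')$. By \eqref{eq:schur}, these two numbers differ by at most
\[
\tfrac12|I|\big(\|\varphi_{F,x}(E)\|^2+\|\varphi_{F,x}(E')\|^2\big).
\]
Integrating over $\omega_x$ first and applying Lemma~\ref{lem:norm}, we obtain
\begin{equation}\label{eq:onecut}
\E|n_F(I)-n_{F\setminus x}(I)|\le CN^{-\beta}(1+N|I|).
\end{equation}

Perform the centroid decomposition with $M=N^{1-\beta/2}$, and let $F_1,F_2,\dots$ be the final pieces. At most $2N^{\beta/2}$ vertices are deleted. Summing \eqref{eq:onecut} over the deletions and the intervals gives
\begin{equation}\label{eq:allcuts}
\sum_{j\le m}\E\Big|n_\T(I_j)-\sum_in_{F_i}(I_j)\Big|\le C(m+\ell)N^{-\beta/2}.
\end{equation}

The vectors $X_i=(n_{F_i}(I_j))_{j\le m}$ are independent. Let $Y_i$ be independent vectors with independent Poisson coordinates and $\E Y_i=\E X_i$. Any random vector $X\in\mathbb N_0^m$ with coordinate sum $T$ satisfies
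\[
\sum_j\big|\Pb(X=e_j)-\E X^{(j)}\big|=\E[T\one_{T\ge2}]\le\E[T(T-1)],\qquad \Pb(T\ge2)\le\E[T(T-1)].
\]
Here $e_j$ is the $j$th unit vector and $X^{(j)}$ the $j$th coordinate. Applying this to $X_i$ and $Y_i$ and using Proposition~\ref{prop:WM}, we get $d_{\rm TV}(X_i,Y_i)\le C|F_i|^2|J|^2$. Hence
\[
d_{\rm TV}\Big(\sum_iX_i,\sum_iY_i\Big)\le C\,MN|J|^2=C\ell^2N^{-\beta/2}.
\]

The bound \eqref{eq:allcuts} controls the probability that $(n_\T(I_j))_j\ne\sum_iX_i$. It also controls the $\ell^1$ distance between the means of the Poisson vectors $\sum_iY_i$ and $(Z_j)_j$, and hence their total variation distance. Since $\ell\le m+\ell^2$, the theorem follows.
\end{proof}

\subsection{Continuity of the intensity}

We first compare the densities of states along a centroid decomposition with parameter $M$. Put $N=|\T|$ and, with the convention $d_{F\setminus x,x}=0$,
\[
e_y=\sum_{F\in\F,\,F\ni y}|d_{F,y}-d_{F\setminus x_F,y}| .
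\]
At most $C|F|^{1/2}$ vertices lie within distance $\log|F|/(2\log\Delta)$ of $x_F$. So \eqref{eq:delete} gives $\sum_{y\in F}|d_{F,y}-d_{F\setminus x_F,y}|\le C|F|^{1-c}$. By \eqref{eq:centroid},
\begin{equation}\label{eq:ey}
\sum_{y\in\T}e_y\le CNM^{-c}.
\end{equation}
By telescoping, $|d_{\T,y}-d_{F,y}|\le e_y$ for every member of $\F$ or final piece $F$ that contains $y$.

\begin{lemma}\label{lem:equi}
The functions $d_\T$, for admissible $\T$ with $|\T|\ge2$, are equicontinuous on $[-E_0,E_0]$.
\end{lemma}

\begin{proof}
Fix a tree $F$ with at least two vertices, a vertex $y$, and a neighbor $u$ of $y$. Then $\sigma_{F,y}=\xi+(\omega_u-\zeta)^{-1}$, where $(\xi,\zeta)$ is independent of $\omega_u$. At any given point $(E,W)$, the pair $(\xi,\zeta)$ is almost surely continuous in $(E,W)$. Translations are continuous in $L^1$, so the law of $\xi+(\omega_u-\zeta)^{-1}$ depends continuously, in total variation, on the parameters $(\xi,\zeta)\in\R^2$. By dominated convergence, $d_F$ is jointly continuous in $(E,W)$. By compactness, the functions $d_F$ with $2\le|F|\le M$ are equicontinuous for each $M$.

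Now decompose $\T$. Each final piece consisting of one vertex is adjacent to a deleted vertex, so there are at most $2\Delta N/M$ of these. By \eqref{eq:ey}, uniformly on $[-E_0,E_0]$,
\[
\Big|d_\T-\sum_{i:\,|F_i|\ge2}\frac{|F_i|}N\,d_{F_i}\Big|\le CM^{-c}.
\]
The weights sum to at most one and $M$ is arbitrary, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
The densities $d_{\T_n}$ are uniformly bounded, and by Lemma~\ref{lem:equi} they are equicontinuous on every compact interval. By the Arzel\`a--Ascoli theorem and weak convergence, they converge locally uniformly to a continuous density $d$ of $\nu$. Thus $\E\,\mu^E_{\T_n}(I)\to d(E)|I|$ for every $E$ and every bounded interval $I$. By Theorem~\ref{thm:main}, the counts in finitely many disjoint bounded intervals converge jointly to independent Poisson variables with these means. This is convergence in distribution of the point processes \cite{Kal}.
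\end{proof}

\section{Localization on local limits of finite trees}

\begin{proof}[Proof of Theorem~\ref{thm:loc}]
By Lemma~\ref{lem:av}, the left side of \eqref{eq:loc} equals
\begin{equation}\label{eq:locint}
\int_{-E_0}^{E_0}\sum_y\E\big[\varrho(\sigma_y)\,\one\{\|\varphi_y\|^2>1/\varepsilon\}\big]\,dE .
\end{equation}
Fix $E$ and a centroid decomposition with parameter $M$. The deleted vertices contribute at most $CN/M$ to the sum. Let $y$ lie in a final piece $F_y$. For $F\in\F$ containing $y$, and $x=x_F$,
\begin{equation}\label{eq:incr}
\varphi_{F,y}=\varphi_{F\setminus x,y}+\varphi_{F,y}(x)\,\varphi_{F\setminus y,x},
\end{equation}
with all functions extended by zero. Indeed, both sides agree at $x$ and $y$ and solve the eigenvalue equation on $F\setminus\{x,y\}$.

Take $\kappa$ from Theorem~\ref{thm:decay}. Let $B_y$ be the event that at least one of the following occurs:
\begin{itemize}
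\item $\|\varphi_{F_y,y}\|^2>M$;
\item $\|\varphi_{F\setminus y,x_F}\|^2>|F|$ for some $F\in\F$ containing $y$;
\item $\varphi_{F,y}(x_F)^2>|F|^{-1-\kappa}$ for some $F\in\F$ containing $y$.
\end{itemize}
Outside $B_y$, the last term of \eqref{eq:incr} has norm at most $|F|^{-\kappa/2}$. These norms have a bounded sum, so $\|\varphi_y\|^2\le C_3M$ for a constant $C_3$.

By Lemma~\ref{lem:norm}, the first two alternatives have total probability at most $CM^{-\beta}$. Moreover $d_{\T,y}\le d_{F,y}+e_y$ for every $F\in\F$ containing $y$. Therefore
\begin{align*}
\E[\varrho(\sigma_y)\one_{B_y}]&\le C\min\{d_{\T,y},\Pb(B_y)\}\\
&\le C\Big(M^{-\beta}+e_y+\sum_{F\in\F,\,F\ni y}\min\big\{d_{F,y},\,\Pb\big(\varphi_{F,y}(x_F)^2>|F|^{-1-\kappa}\big)\big\}\Big).
\end{align*}
Sum over $y$, apply Theorem~\ref{thm:decay} in each $F$, and use \eqref{eq:centroid} and \eqref{eq:ey}. The total is at most $CNM^{-c}$. For $\varepsilon\le1/C_3$, the choice $M=1/(C_3\varepsilon)$ bounds \eqref{eq:locint} by $CN\varepsilon^c$. For larger $\varepsilon$ this bound is trivial. This proves \eqref{eq:loc}, after decreasing $\kappa$.

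Now let $(\mathcal G,W,o)$ be a local limit of $\T_n$. Let $m_n$ be the spectral measure of $H_{\T_n}$ at a uniformly chosen vertex, and let $m$ be that of $H_{\mathcal G}$ at $o$. By Skorokhod's theorem we may assume that the rooted trees and their potentials converge locally almost surely. Finitely supported functions form a core for $H_{\mathcal G}$. So the resolvents converge strongly, and $m_n\to m$ weakly.

Let $\Phi_\varepsilon(m)$ be the total mass of those atoms of $m$ in $[-E_0,E_0]$ that have mass at least $\varepsilon$. There are at most $1/\varepsilon$ such atoms. Passing to subsequences along which their positions and masses converge shows that $\limsup_n\Phi_\varepsilon(m_n)\le\Phi_\varepsilon(m)$. The bound \eqref{eq:loc} says that
\[
\E\big[m_n([-E_0,E_0])-\Phi_\varepsilon(m_n)\big]\le C\varepsilon^\kappa .
\]
By Fatou's lemma, $\E\,m((-E_0,E_0))\le\E\,m_{\rm pp}(\R)+C\varepsilon^\kappa$. Letting $\varepsilon\to0$ and then $E_0\to\infty$ shows that $m$ is almost surely pure point.

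Local limits of finite networks are unimodular. In a unimodular network, a property that holds almost surely at the root holds almost surely at every vertex \cite[Lemma~2.3]{AL}. Hence the spectral measures at all vertices of $\mathcal G$ are pure point.
\end{proof}

\appendix

\section{The one-dimensional estimates}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:chain}]
The logarithm of $|R_j|$ is integrable, because $\E|R_j|^s\le C$ and $|R_j|^{-1}\le|U_j|+|R_{j-1}|$.

(a) The determinant $D=1/P_k(z)$ is affine in each $U_j$. If $U_j$ is replaced by an independent copy $U_j'$, then $|D|$ is divided by
\[
X_j=\frac{|U_j-\zeta_j|}{|U_j'-\zeta_j|}\le1+\frac{|U_j-U_j'|}{|U_j'-\zeta_j|},
\]
where $\zeta_j$ depends only on the other variables. By \eqref{eq:frac}, the Cauchy--Schwarz inequality and symmetry,
\[
\E\big[X_j^{s/2}+X_j^{-s/2}\,\big|\,(U_i)_{i\ne j}\big]\le C .
\]
The martingale differences of $\log|D|$ are $M_j=\E[\log X_j\mid U_1,\dots,U_j]$. By Jensen's inequality, $\E[e^{s|M_j|/2}\mid U_1,\dots,U_{j-1}]\le C$. Since $M_j$ is conditionally centered, it follows that
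\[
\E[e^{\lambda M_j}\mid U_1,\dots,U_{j-1}]\le e^{C\lambda^2}\qquad(|\lambda|\le s/4).
\]
The exponential Chebyshev inequality gives (a).

(b) Let primes denote an independent copy of the chain, started from the same $z$, and put $L_j=\E\log|R_j-R_j'|$ for $j\ge1$. With $S_j=U_j-R_{j-1}$ we have $|R_j-R_j'|=|R_jR_j'||S_j-S_j'|$. Hence
\begin{equation}\label{eq:L}
L_j=2\,\E\log|R_j|+\E\log|S_j-S_j'| .
\end{equation}
All terms are finite, since $S_j-S_j'$ has a bounded density and a finite $s$-moment. Also $L_j\le C$.

Write $\chi_X$ for the characteristic function of $X$. For real $\xi$ and $\eta>0$, Frullani's integral gives
\[
\log|\xi+i\eta|=\int_0^\infty\big(e^{-t}-e^{-\eta t}\cos t\xi\big)\,\frac{dt}t .
\]
Apply this to $S_j-S_j'$ and to $R_{j-1}-R_{j-1}'$, take expectations, subtract, and let $\eta\downarrow0$. For $j\ge2$ we obtain
\[
\E\log|S_j-S_j'|-L_{j-1}=\int_0^\infty|\chi_{R_{j-1}}(t)|^2\big(1-|\chi_{U_j}(t)|^2\big)\frac{dt}t .
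\]
Since $\E|R_{j-1}|^s\le C$, we have $|\chi_{R_{j-1}}|\ge1/2$ on a fixed interval $[0,t_0]$. Also $|\chi_{U_j}(t)|\le|\chi_\omega(t)|<1$ for $t>0$, where $\omega$ has density $\varrho$. So the integral is at least a constant $c>0$, and \eqref{eq:L} gives
\[
2\,\E\log|R_j|\le L_j-L_{j-1}-c\qquad(j\ge2).
\]
For $j=1$ it gives $2\,\E\log|R_1|=L_1-\E\log|U_1-U_1'|\le L_1+C$. Summing over $j$ proves (b).

(c) Run the recursion from $z$ and from $z'$ with the same $U_j$. As in \eqref{eq:contr},
\[
R_n(z)-R_n(z')=\big(R_1(z)-R_1(z')\big)\prod_{j=2}^nR_j(z)\prod_{j=2}^nR_j(z').
\]
The first factor has a bounded $s$-moment. Given $U_1$, parts (a) and (b) apply to both products. So the difference tends to zero in probability as $n\to\infty$, uniformly in $z$, $z'$ and the chain.

Given $U_1,\dots,U_n$, the laws of $R_{n+1}(z)$ and $R_{n+1}(z')$ are within $\frac12\|\varrho-\varrho(\cdot+\delta)\|_1$ in total variation, where $\delta=R_n(z)-R_n(z')$. This bound tends to zero with $\delta$. Hence there is a constant $n_0$ such that, for every chain and all $z,z'$, the laws after $n_0$ steps are within $1/2$. The sequence $(R_j)$ is a Markov chain, and the maximal total variation distance between its transition laws is submultiplicative. This gives the bound $2^{-\lfloor k/n_0\rfloor}$.
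\end{proof}

\section{Discussion}

The exponent $\kappa$ produced by the proof is small and depends on $\varrho$; we make no claim about its optimal value. The rate in Theorem~\ref{thm:main} is for approximation by Poisson variables with the exact means. A rate towards the homogeneous limit in Theorem~\ref{thm:limit} would also require a modulus of continuity for $d_\T$ and a rate for its convergence. Singular single-site distributions and unbounded degrees are not covered.

The tree structure enters most strongly in \eqref{eq:harm}. On a tree, the Green function along a path is a product of Herglotz functions, so the logarithm of its modulus is harmonic in the boundary values. With several channels, as on the product of a tree with a finite graph, it is in general only subharmonic. The resulting inequality points the wrong way for our purpose, and we do not know whether the Poisson law persists there at weak disorder.

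Finally, Theorem~\ref{thm:main} shows that no choice of shape or boundary potential produces level repulsion on large trees of bounded degree. Examples that link absolutely continuous spectrum to random matrix statistics in this model must therefore come from graphs with cycles, such as the random regular graphs proposed in \cite{AW}.

\end{document}
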